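\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sw}{\mathsf w}

\newtheorem{theorem}{Theorem}[section]
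\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Nonlinear vortex axisymmetrization, inviscid damping, and vorticity depletion in the 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth, strictly decreasing vortices are asymptotically stable for the nonlinear 2D Euler equations in the plane under $m$-fold symmetric perturbations, for every $m\geq2$. The vortex is compactly supported and carries no Kelvin waves, and the perturbation is small in a Gevrey class of index close to one. The perturbation may occupy the core of the vortex, where the shear vanishes. The vorticity converges weakly to a nearby radial vortex and scatters to a passive scalar. The radial and angular velocities relax in $L^2$ at the rates $t^{-2}$ and $t^{-1}$, and the non-radial vorticity is depleted from the core. Nonlinear axisymmetrization appears to have been known only near a point vortex. The proof measures regularity with a space-time scaling vector field, and so does not need a smooth vorticity profile.
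\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of results}
We study the incompressible Euler equations on $\RR^2$, written in polar coordinates as
\begin{align}\label{eq:Euler}
\de_t\omega+u^r\de_r\omega+\frac{u^\theta}{r}\de_\theta\omega=0,\qquad (u^r,u^\theta)=\Big(\frac1r\de_\theta\psi,-\de_r\psi\Big),\qquad -\Delta\psi=\omega,\qquad \omega|_{t=0}=\omega^{in}.
\end{align}
Smooth compactly supported data have a unique global smooth solution. Every radial vorticity $\Omega(r)$ is a steady state. Its angular velocity $u$ and its normalized gradient $\beta$ are
\begin{align*}
u(r)=\frac1{r^2}\int_0^r\Omega(r')r'\dd r',\qquad \beta(r)=-\frac{\Omega'(r)}{r}.
\end{align*}
We write $\avg h$ for the average of $h$ in $\theta$, and $h_{\neq}=h-\avg h$. The question addressed here is whether a solution of \eqref{eq:Euler} that starts near $\Omega$ returns to radial symmetry as $t\to\infty$.

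\subsection{Background}
Experiments and formal asymptotics indicate that it does: the differential rotation winds the perturbation into a spiral, whose velocity field decays \cite{BG,Sch}. For the \emph{linearized} equations around a strictly decreasing vortex, this was proved by Bedrossian, Coti Zelati and Vicol \cite{BCV}. They also showed that the non-radial vorticity is expelled from the core. This is the analogue for vortices of the \emph{vorticity depletion} found for shear flows in \cite{BoM,WZZ}. Ionescu and Jia \cite{IJlin} developed the linear theory in Gevrey classes and obtained the depletion exponent $\sqrt{k^2+8}$ for the $k$-th angular mode; see also \cite{RWWZ,Jia}. Recent linear results on flows with critical points include \cite{BCJ,DJ}.

Nonlinear inviscid damping was first proved by Bedrossian and Masmoudi \cite{BM} near Couette flow, for Gevrey perturbations. It was extended to monotone shear flows in \cite{IJacta,MZ}, and to perturbations that are flat at the walls of a channel in \cite{HIZ}. Some high regularity is needed, because of echoes \cite{DM}. In the plane, the result closest to ours is that of Ionescu and Jia \cite{IJpoint}, who proved axisymmetrization for perturbations of a \emph{point} vortex that are supported away from it. In all these works the shear is bounded below on the support of the perturbation.

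For a smooth vortex the nonlinear problem has remained open, and \cite{BCV,IJlin} identify two obstacles. First, the shear $ru'(r)\approx-r^2$ vanishes at the core. A smooth elliptical perturbation is also of size $r^2$, so it has the same relative strength at all small scales. Second, the core emits a signal that oscillates with the frequency $u(0)$ and decays only algebraically. As a result the profile $\omega(t,r,\theta+tu(r))$ is not uniformly smooth, even for the linearized flow. The nonlinear proofs above control echoes through the Gevrey regularity of this profile.

\subsection{Statement of main results}
We denote by $G^s$ the Gevrey class of functions with $\sup|\de^\alpha h|\leq C^{1+|\alpha|}(|\alpha|!)^s$. A function is \emph{$m$-fold symmetric} if it is invariant under the rotation by $2\pi/m$. Our assumptions on the vortex are the following.
\begin{enumerate}[label=(V\arabic*)]
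\item\label{V1} $\Omega\in G^s(\RR^2)$ is radial and vanishes for $r\geq R_0$.
\item\label{V2} $\beta(r)>0$ for $0\leq r<R_0$.
\item\label{V3} For every nonzero $\varphi\in H^1(\RR_+,r\dd r)_{\rm loc}$ with $\int_0^\infty(|\varphi'|^2+r^{-2}|\varphi|^2)r\dd r<\infty$,
\begin{align*}
\int_0^\infty\Big(|\varphi'|^2+\frac{m^2}{r^2}|\varphi|^2\Big)r\dd r>\int_0^{R_0}\frac{\beta|\varphi|^2}{u(r)-u(R_0)}\,r\dd r .
\end{align*}
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $m\geq2$ and $1<s<21/20$, assume \ref{V1}--\ref{V3}, and fix $R\geq R_0$ and $L\geq1$. For every $\eps>0$ there is $\eps_0>0$ with the following property. Let $\omega^{in}$ be $m$-fold symmetric, supported in $\{r\leq R\}$, and such that
\begin{align*}
\sup_{\RR^2}|\de^\alpha(\omega^{in}-\Omega)|\leq\eps_0L^{|\alpha|}(|\alpha|!)^s\qquad\text{for all }\alpha .
\end{align*}
Then there is a Lipschitz function $\omega_\infty(r,\theta)$, supported in $\{r\leq R+1\}$, with $\norm{\omega_\infty-\Omega}_{L^\infty}\leq\eps$, for which the following holds. The angular velocity $u_\infty$ of the vortex $\Omega_\infty=\avg{\omega_\infty}$ satisfies $u_\infty'<0$ for $r>0$, and for all $t\geq1$ the solution of \eqref{eq:Euler} obeys
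\begin{align}
t^2\norm{u^r(t)}_{L^2(\RR^2)}+t\norm{u^\theta(t)-ru_\infty}_{L^2(\RR^2)}&\leq\eps,\label{eq:damping}\\
|\omega(t,r,\theta+tu_\infty(r))-\omega_\infty(r,\theta)|&\leq\eps\,t^{-1/4},\label{eq:scattering}\\
|\omega_{\neq}(t,r,\theta)|&\leq\eps\,r^2(r^2+t^{-1})^{1/4}.\label{eq:depletion}
\end{align}
\end{theorem}

By \eqref{eq:scattering} and the Riemann--Lebesgue lemma, we obtain the following.

\begin{corollary}[Vortex axisymmetrization]
Under the assumptions of Theorem \ref{thm:main}, $\omega(t)\rightharpoonup\Omega_\infty$ weakly in $L^2(\RR^2)$ as $t\to\infty$. In particular, every steady, uniformly rotating or time-periodic solution with such data is radial.
\end{corollary}

\begin{remark}\label{rmk:V3}
Condition \ref{V3} excludes Kelvin waves, that is, neutral modes whose critical layer lies outside the vortex. If the reverse strict inequality holds for some $\varphi$, such a mode exists and even linear damping fails. The condition holds for \emph{every} vortex satisfying \ref{V1}--\ref{V2} once $m$ is large, since $r^2\beta/(u-u(R_0))$ is bounded. It holds for all $m\geq2$ for the Gaussian vortex cut off at a large radius (Lemma \ref{lem:example}).
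\end{remark}

\begin{remark}
The case $m=2$ contains the elliptical perturbations, which do not vanish faster than $r^2$ initially. Estimate \eqref{eq:depletion} shows that the core becomes circular. This gain makes the nonlinear problem subcritical at the origin.
\end{remark}

\begin{remark}
The rates in \eqref{eq:damping} are those of the linearized flow. We have not optimized the exponents $1/4$ and $21/20$. We do not treat perturbations without symmetry, which move the center of the vortex. Nor do we treat vortices with unbounded support, such as the Gaussian itself.
\end{remark}

From now on all functions are $m$-fold symmetric. Implicit constants may depend on $\Omega,m,s,R$ and on the radius $\lambda$ fixed below, but not on $t$, $T$, $\eps$, the angular mode $k$, or the multi-index $\alpha$. Exponents denoted by $C$ are absolute.

\section{Preliminaries and outline of the proof}

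\subsection{Coordinates adapted to the mean flow}
By symmetry the origin is a stagnation point, so $u_c=\omega(t,0)/2$ is constant. We pass to the frame of the core by replacing $\theta$ with $u_ct-\theta$, and set
\begin{align*}
I=r^2/2,\qquad \zeta=2u_c-\omega,\qquad \Delta\phi=\zeta_{\neq},\qquad w=u_c-\avg{u^\theta}/r .
\end{align*}
Then $\zeta$ is transported by $\dot I=-\de_\theta\phi$, $\dot\theta=w+\de_I\phi$, and $\avg\zeta=(2+r\de_r)w$. For the vortex $\Omega$, the function $w$ equals $w_0=u(0)-u$, which is increasing and comparable to $r^2$ near $0$. We rescale time so that $w_0(R+2)=1$.

Fix a nondecreasing $v\in G^s(\RR)$ with $v=\e^y$ for $y\leq0$ and $v$ constant for $y\geq1$. As in \cite{BM}, we use a radial variable adapted to the mean flow: we write $I=I(t,y)$, $y\in\RR$, so that $w$ is nearly equal to $v$ for $y\leq0$. Let $I_0(y)$ be defined by $w_0=\e^y$ for $y\leq0$, and extended to a Gevrey diffeomorphism that is a multiple of $\e^y$ for $y\geq1$. Define $I^{in}(y)$ in the same way from $w|_{t=0}$, close to $I_0$ and equal to it for $y\geq1$. Let $y_*<0$ correspond to $r=R+1$. We will have $I(t,y)=I^{in}(y)$ if $y\geq y_*$ or $t\leq T_0$, where $T_0$ is large. Put
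\begin{align*}
J=\de_yI,\qquad p=\frac{2I}{J}=r\de_ry,\qquad j=\frac Jv,\qquad \nu=\frac{\de_tI}{J},\qquad b=2+p+\de_yp .
\end{align*}
The functions $j$ and $b$ are used for $y\leq0$. Since $b=0$ on $[y_*,0]$, we extend $b$ by zero. A subscript $0$ refers to the same objects built from $I_0$. As $y\to-\infty$ we have $p\to2$ and $b\to4$.

The radial vorticity for which $w=v$ is $\zeta_c=(2+p)v$. Our unknowns are
\begin{align*}
g=\frac jv(\zeta-\zeta_c),\quad F=v^2g_{\neq},\quad M=\int_{-\infty}^yv^2\avg g\dd y',\quad \mu=\frac M{v^2},\quad \Phi=\frac\phi v,\quad U=\frac1v\Big(\de_y\phi+\frac Mp,\ \de_\theta\phi\Big).
\end{align*}
Note that $M=2I(w-v)$ for $y\leq0$, and $\avg g=(2+\de_y)\mu$. While $\omega$ is supported in $\{r\leq R+1\}$, the functions $g$ and $M$ vanish on $[y_*,0]$, and we extend them by zero. The Biot--Savart law becomes
\begin{align*}
\cA\phi=F,\qquad \cA=\de_yp\,\de_y+p^{-1}\de_\theta^2 .
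\end{align*}

The particle velocity in the variables $(y,\theta)$ is $(A,\,v+U_1/j)$, with $A=-\nu-\de_\theta\Phi/j$, and it preserves the measure $J\dd y\dd\theta$. Moreover $\de_y\zeta_c=vb$, and the time derivative of $\zeta_c$ at fixed $r$ is $-(2+p\de_y)(\nu v)$. Hence $v^2g=J(\zeta-\zeta_c)$ solves
\begin{align}\label{eq:cons}
\de_t(v^2g)+\de_y(Av^2g)+\de_\theta\big((v+U_1/j)v^2g\big)=v^2b\,\de_\theta\Phi+\de_y(pjv^2\nu).
\end{align}
We use three forms of this equation. With $Y=\de_y+tv\de_\theta$, the transport form is
\begin{align}
\cV g&=Eg+b\,\de_\theta\Phi+(2+\de_y)(pj\nu),\qquad \cV=\de_t+v\de_\theta+AY+B\de_\theta,\label{eq:g}\\
B&=\frac{U_1}j-tvA=\frac1j\Big(Y\Phi+\Phi+\frac{v\mu}p\Big)+tv\nu,\qquad E=2\nu+\de_y\nu+\Big(1-\frac{\de_yj}j\Big)\frac{\de_\theta\Phi}j .\notag
\end{align}
With $\cH=\cA-b$, the non-radial part of \eqref{eq:cons} is
\begin{align}
&\de_tF+v\de_\theta F-vb\,\de_\theta\phi=\cN,\qquad\text{that is,}\qquad \cH\de_\theta\phi=v^{-1}(\cN-\de_tF),\label{eq:F}\\
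&\cN=v^2(Eg-AYg-B\de_\theta g)_{\neq}=-\big(\de_y(Av^2g)+\de_\theta(U_1v^2g/j)\big)_{\neq}.\label{eq:N}
\end{align}
The radial part, integrated in $y$, is
\begin{align}\label{eq:mu}
\de_t\mu=\nu\avg g+pj\nu+\cR,\qquad \cR=\frac{\avg{g\,\de_\theta\Phi}}j=\frac{\de_y\big(p\avg{\de_\theta\phi\,\de_y\phi}\big)}{jv^3}.
\end{align}

It remains to choose $I(t,y)$. Fix $\Theta,\vartheta\in G^s(\RR)$ such that $\Theta=0$ near $(-\infty,1]$, $\Theta=1$ near $[3/2,\infty)$, $\operatorname{supp}\vartheta\subset(3/2,2)$ and $\int\vartheta(t)\dd t/t=1$. For dyadic $T=2^iT_0$ and $t\in[T,2T]$ we set $p_T=p(T,\cdot)$ and
\begin{align}\label{eq:coord}
I(t)=I(T)-\Theta(t/T)\frac{v\bar\mu_T}{p_T},\qquad \bar\mu_{T_0}=0,\qquad \bar\mu_{2T}(y)=\int\vartheta(t/T)\mu(t,y)\frac{\dd t}t .
\end{align}
Thus the mismatch $\mu$ is measured in the second half of each dyadic interval and corrected in the first half of the next. Because of this delay, the coordinates will be more regular than the solution. By \eqref{eq:mu}, the function $\tilde\mu=\mu-(1-\Theta(t/T))\bar\mu_T$ solves
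\begin{align}\label{eq:mutilde}
\de_t\tilde\mu=\nu\avg g+T^{-1}\Theta'(t/T)(1-p/p_T)\bar\mu_T+\cR .
\end{align}

\subsection{The scaling vector field and the norms}
We measure regularity with the vector fields
\begin{align*}
\Gamma=(S,\de_\theta),\qquad S=t\de_t-\de_y .
\end{align*}
For $y\leq0$ the field $S=t\de_t-v\de_v$ annihilates both the phase $\theta-tv$ of the filaments and the phase $\theta$ of the signal from the core. There it commutes with $Y$ and with $t(\de_t+v\de_\theta)=S+Y$. Scaling fields of this kind go back to Klainerman \cite{Kl}. Regularity with respect to $S$ is a physical-space counterpart of the regularity of the spectral density function in \cite{IJlin}. The field $Y$ is that of the vector field method of \cite{WZZhu,RWWZ}.

\paragraph{Weighted norms.}
Function spaces are taken on the cylinder with the measure ${\rm d}y\dd\theta$, and $\nabla=(\de_y,\de_\theta)$. We write $\nabla^{\leq i}(h)$ for a finite sum of derivatives of order at most $i$ of terms of the form $h$. Fix $\gamma=1/4$. At the scale $T\geq1$ let $\xi=Tv$, so that $\{\xi<1\}$ is the part of the core that has not yet been mixed. With $h^\flat(\theta)=\lim_{y\to-\infty}h$, define
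\begin{align*}
\norm h_a&=\norm{h^\flat}_{L^2_\theta}+\norm{\xi^{-\gamma}(h-h^\flat)}_{L^2(\xi<1)}+\norm{\xi^{-a}h}_{L^2(\xi\geq1)},\\
|h|_a&=\norm{(1+\xi)^{-a}h}_{L^\infty(y<0)}+\norm{\xi^{-\gamma}(h-h^\flat)}_{L^2_yL^\infty_\theta(\xi<1)},\\
[h]_a&=\norm h_a+\norm{Yh}_a+|h|_a .
\end{align*}
Let $H^i_a$ consist of the functions with $i$ derivatives in $\norm\cdot_a$, and let $H^{-i}_a$ consist of the sums $\nabla^{\leq i}(h)$ with $\norm h_a<\infty$. The space $\mathring H^{i}_a$ is defined in the same way, with $h^\flat=0$ in addition. For $T=1$ the index $a$ is irrelevant and we replace it by $*$. Directly from the definitions, on $\{y<0\}$,
\begin{align}\label{eq:prod}
\norm{h_1h_2}_{a_1+a_2}\lesssim|h_1|_{a_1}\norm{h_2}_{a_2},\qquad |h_1h_2|_{a_1+a_2}\lesssim|h_1|_{a_1}|h_2|_{a_2},\qquad |\xi|_1\lesssim1 .
\end{align}
Since $\xi\lesssim T$, we also have
\begin{align}\label{eq:scale}
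\norm h_{a+\gamma}\leq\norm h_a\lesssim T^\gamma\norm h_{a+\gamma},\qquad \norm h_*+T^\gamma\norm{h^\flat}_{L^2_\theta}\approx T^\gamma\norm h_\gamma,\qquad |h|_0\lesssim|h|_*\lesssim T^\gamma|h|_0 ,
\end{align}
and the first chain holds for $|\cdot|_a$ as well. The derivative in $y$ of $\norm{h(y,\cdot)}^2_{H^1_\theta}$ is $2\operatorname{Re}(Yh,h)_{H^1_\theta}=2\operatorname{Re}(\de_yh,h)_{H^1_\theta}$. This gives the Sobolev inequalities
\begin{align}\label{eq:sob}
|h|_a\lesssim\sum_{i\leq1}\big(\norm{\de_\theta^ih}_a+\norm{\de_\theta^iYh}_a\big),\qquad |h|_0\lesssim\sum_{i\leq1}\big(\norm{\de_\theta^ih}_{\gamma-1}+\norm{\de_\theta^i\de_yh}_\gamma\big),
\end{align}
where the second uses $2\gamma-1\leq0$.

\paragraph{Gevrey norms.}
Fix $\sigma=21/20>s$. For a norm $X$ on the cylinder and a radius $\rho$, let
\begin{align*}
\norm h_{X;\rho}=\sum_{\alpha}\sw_\alpha(\rho)\norm{\Gamma^\alpha h}_X,\qquad \sw_\alpha(\rho)=\frac{\rho^{|\alpha|}}{\alpha!\,(|\alpha|!)^{\sigma-1}} .
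\end{align*}
All such norms of the solution are finite and continuous in time (Lemma \ref{lem:apriori}). Each $\Gamma$ costs a factor $\varkappa^{-\sigma}$ if the radius is lowered by $\varkappa$. Powers of $v$ and $t$ can be moved through $\Gamma^\alpha$ at the cost of a constant. We have
\begin{align}\label{eq:leibniz}
\sw_\alpha\binom\alpha{\alpha'}=\sw_{\alpha'}\sw_{\alpha-\alpha'}\binom{|\alpha|}{|\alpha'|}^{1-\sigma},\qquad \binom nl\gtrsim n(3/2)^l\quad\text{for }1\leq l\leq n/2 .
\end{align}
So \eqref{eq:prod} holds in the Gevrey norms. Let $\lambda$ be small, let $\lambda_*=(7/10)^{\sigma-1}\lambda$, and let $\rho\leq\lambda$. Splitting the Leibniz sum at $|\alpha'|=|\alpha|/2$ gives the tame estimate
\begin{align}\label{eq:tame}
\norm{h_1h_2}_{\rho}\lesssim\norm{h_1}_{\lambda_*}\norm{h_2}_\rho+\norm{h_1}_\rho\norm{h_2}_{\lambda_*}.
\end{align}
In each of the two terms the norms may be assigned in any way allowed by \eqref{eq:prod}. We call the factor measured at the radius $\lambda_*$ the \emph{low} factor, and the other the \emph{high} factor. Since $7/10>2/3$, the low factor may carry a bounded number of extra derivatives $\Gamma$.

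\subsection{Outline of the proof}
The constants are chosen in this order: a small absolute $\eta>0$ and $\delta=\eta/60$, a small $\lambda$, a large $C_*$, a large $T_0$, a small $\eps$, and $\eps_0$. We prove Theorem \ref{thm:main} with a constant multiple of $\eps$ in the conclusions. On the interval $[T,2T]$ we use the radii
\begin{align*}
\rho_i=\lambda_T\e^{-iT^{-\delta}},\qquad \rho_+=\rho_3(1+T^{-3\eta}),\qquad \lambda_{T_0}=\lambda,\qquad \lambda_{2T}=\rho_4 .
\end{align*}
For $T_0$ large they all exceed $(3/4)^{\sigma-1}\lambda>\lambda_*$. Given $t_*\in[T,2T]$, the decay of the solution is measured by
\begin{align*}
\cD(\rho)=\sup_{[T,t_*]}\Big\{T^\gamma\big([g]_{\gamma;\rho}+|Yg|_{\gamma;\rho}\big)+T^{1+\gamma}\big([\nabla\Phi]_{\gamma;\rho}+[\Phi]_{\gamma-1;\rho}+|Y\Phi|_{0;\rho}\big)+T^{1/3}[\mu]_{-1;\rho}\Big\}.
\end{align*}
In Lemma \ref{lem:group} we construct a norm $\norm F_\cX\approx\norm{v^{-2}F}_*$ that does not increase under the linearized flow. We prove by induction that the following holds for every dyadic $T\geq T_0$.
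\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $\norm{F(T)}_{\cX;\lambda_T}\leq(2-T^{-1/20})\eps$ and $\norm{\avg g(T)}_{*;\lambda_T}\leq\eps$.
\item\label{H2} $\norm{\mu(T)-\bar\mu_T}_{-1;\lambda_T}\leq\eps T^{-2/5}$. Moreover $\sum_{i\leq8}\norm{\de_y^i(\bar\mu_T/p_T)}_{-1;\lambda_T}\leq\eps T^{-1/3}$, and the same holds at all earlier dyadic times.
\item\label{H3} $\omega(T)$ is supported in $\{r\leq R+\frac12-\frac1T\}$, and $\cD(\lambda_*)\leq\frac12$ for $t_*=T$.
\end{enumerate}
For $T=T_0$ this follows from Lemma \ref{lem:apriori}. By \ref{H2}, \eqref{eq:scale} and \eqref{eq:sob}, the increments of $I/v$ in \eqref{eq:coord} have size $\eps T^{-1/12}$ in $|\cdot|_*$, and so they are summable. Hence on $[T,2T]$, at the radius $\rho_0$ and for $i\leq5$,
\begin{align}\label{eq:coef}
\begin{split}
&|\de_y^i(p-p_0)|_*+|\de_y^i(j-j_0)|_*+|\de_y^i(t\de_tp)|_*\lesssim\eps,\\
&T|\de_y^i\nu|_{-1}+T\norm{\de_y^i\nu}_{-1}+[\bar\mu_T]_{-1}+|1-p/p_T|_0\lesssim\eps T^{-1/3}.
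\end{split}
\end{align}
For $y\geq0$ the function $p$ is independent of time and $\eps$-close to $p_0$. The letter $c$ will denote a \emph{coefficient}: a product of $p^{\pm1}$, $j^{\pm1}$, $t\de_tp$, $v'/v$, a fixed cutoff, and their first few $y$-derivatives. The cutoff $\chi(y)$ equals $1$ for $y\leq y_*$ and is supported in $\{y<0\}$. By \eqref{eq:coef}, multiplication by a coefficient is bounded in all the spaces we use.

Assume \ref{H1}--\ref{H3}, and suppose that on $[T,t_*]$
\begin{align}\label{eq:boot}
\norm g_{*;\rho_+}\leq C_*\eps,\qquad \cD(\lambda_*)\leq1,\qquad \operatorname{supp}\omega\subset\{r\leq R+1\}.
\end{align}
The proof rests on three propositions, all stated under these assumptions. The first converts regularity into decay. It is proved in Section \ref{sec:decay}.

\begin{proposition}[Inviscid damping and depletion]\label{prop:decay}
If $\lambda_*\leq\rho\leq\rho_+-T^{-4\eta}$, then $\cD(\rho)\lesssim(\rho_+-\rho)^{-C}\eps$.
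\end{proposition}

The second shows that echoes cause only a subexponential growth. As in \cite{MV,GNR}, we exploit the decrease of the radius in time. The new point is that, in $L^2$ norms in time with the corresponding exponential weight, the rates $T^{-1}$ and $T^{-2}$ for the velocity hold with a loss of less than one derivative. This is proved in Section \ref{sec:high}.

\begin{proposition}[High derivatives]\label{prop:high}
On $[T,t_*]$ we have $\norm g_{*;\rho_2}\lesssim\eps T^C\exp(T^\eta)$.
\end{proposition}

The third, proved in Section \ref{sec:low}, treats the nonlinearity as an integrable source. It may lose derivatives, since we only need it for $|\alpha|\leq T^{3\eta}$.

\begin{proposition}[Low derivatives and new coordinates]\label{prop:low}
On $[T,t_*]$ we have $\norm F_{\cX;\rho_3}\leq(2-(2T)^{-1/20})\eps$ and $\norm{\avg g}_{*;\rho_3}\leq\eps$. If $t_*=2T$, then \ref{H2} holds at time $2T$.
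\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $|\alpha|\leq T^{3\eta}$ we have $\sw_\alpha(\rho_+)\leq\e\,\sw_\alpha(\rho_3)$. For $|\alpha|>T^{3\eta}$ we have $\sw_\alpha(\rho_+)\leq\exp(-T^{2\eta})\sw_\alpha(\rho_2)$. Propositions \ref{prop:high} and \ref{prop:low} thus give $\norm g_{*;\rho_+}\leq C_1\eps$, with $C_1$ independent of $C_*$ if $T_0$ is large. We take $C_*\geq2C_1$, and large enough that the first bound in \eqref{eq:boot} is strict at $t=T$. Proposition \ref{prop:decay} gives $\cD(\lambda_*)\lesssim\eps$. Since $v\approx r^2$, this means that for $r\leq R+2$
\begin{align}\label{eq:pointwise}
|u^r|\lesssim\eps r\,t^{-5/4}(1+tr^2)^{-3/4},\qquad |u^\theta_{\neq}|\lesssim\eps r\,t^{-1},\qquad |\omega_{\neq}|\lesssim\eps r^2(r^2+t^{-1})^{1/4}.
\end{align}
In particular the support grows by $O(\eps/T)$ on $[T,t_*]$. So all three bounds in \eqref{eq:boot} improve. By continuity they hold with $t_*=2T$, and \ref{H1}--\ref{H3} follow at time $2T$. Hence \eqref{eq:pointwise} holds for all $t\geq T_0$.

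Denote by $y(t,r)$ and $v(t,r)$ the coordinates as functions of $r\leq R+1$. By \eqref{eq:coef} they converge to limits $y_\infty(r)$ and $v_\infty(r)$, with $v_\infty'>0$, and
\begin{align*}
t^{-1}|y-y_\infty|+|v-v_\infty|+|w-v|\lesssim\eps t^{-4/3}.
\end{align*}
Here we used $w-v=v\mu/(pj)$. Set $u_\infty=u_c-v_\infty$ for $r\leq R+1$. For $r\geq R+1$ set $u_\infty=\avg{u^\theta}/r$, which does not depend on time. In that region $\phi$ is harmonic, contains only modes $|k|\geq2$, and is $O(\eps t^{-2})$. Together with \eqref{eq:pointwise}, this proves \eqref{eq:damping} and \eqref{eq:depletion}.

Next, $(\de_t+v\de_\theta)\zeta=-AY\zeta-B\de_\theta\zeta$, where $|A|+|B|\lesssim\eps t^{-5/4}$ and $|Y\zeta|+|\de_\theta\zeta|\lesssim v$. So $\zeta(t,y,\theta+tv)$ converges uniformly at the rate $\eps t^{-1/4}$, and its derivatives in $(y,\theta)$ are $O(v)$. Replacing $y$ and $v$ by $y_\infty$ and $v_\infty$ changes it by $O(\eps t^{-1/3})$. In the original variables this is \eqref{eq:scattering}. The angular velocity of $\avg{\omega_\infty}$ is the limit of $\avg{u^\theta}/r$, which is $u_\infty$. For $1\leq t\leq T_0$ the estimates follow from Lemma \ref{lem:apriori}.
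\end{proof}

\section{The linearized problem}
In this section all functions have zero mean in $\theta$, so that only the modes $|k|\geq m\geq2$ occur. With $\ell=\log r$, where $r^2=2I_0(y)$, we have
\begin{align*}
-p_0\cA_0=-\de_\ell^2-\de_\theta^2,\qquad p_0b_0=r^2\beta/w_0\geq0,\qquad \lim_{y\to-\infty}p_0b_0=8 .
\end{align*}

\subsection{Elliptic estimates}
\begin{lemma}\label{lem:ell}
For $i\in\{0,1,2\}$, the following maps are bounded uniformly in $T\geq1$.
\begin{enumerate}[label=(\alph*)]
\item $\cH_0^{-1}:H^{i-2}_a\to H^i_a$ for $a\in\{\gamma-1,\gamma\}$; \ $\cH_0^{-1}:vH^{i-2}_\gamma\to vH^i_\gamma$; \ $\cH_0^{-1}:v^{-1}H^{i-2}\to v^{-1}H^i$.
\item $\cA_0^{-1}:H^{i-2}\to H^i$; \ $\cA_0^{-1}:v\mathring H^{i-2}_{-1}\to vH^i_{-1}$.
\end{enumerate}
If \eqref{eq:coef} holds and $\lambda,\eps$ are small, the same estimates hold for $\cH$ and $\cA$ in the Gevrey norms of any radius $\rho\leq\rho_0$.
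\end{lemma}
\begin{proof}
For a bounded potential $V\geq0$ and a Lipschitz function $\varpi(\ell)$ we have Agmon's identity
\begin{align}\label{eq:agmon}
\operatorname{Re}\int\e^{2\varpi}\bar\varphi\,(-\de_\ell^2+k^2+V)\varphi\dd\ell=\int|\de_\ell(\e^\varpi\varphi)|^2+(k^2+V-|\varpi'|^2)|\e^\varpi\varphi|^2\dd\ell .
\end{align}
If $k^2+V-|\varpi'|^2$ has a positive lower bound, the operator is invertible from $\e^{-\varpi}H^{-1}$ to $\e^{-\varpi}H^1$. The cases $i=2$ and $i=0$ follow by elliptic regularity and duality. Recall that $v\approx\min(r^2,1)$. Each weight in the lemma is equivalent to some $\e^{\varpi}$ with $|\varpi'|\leq5/2$, and with $\varpi'=0$ outside a half-line on which $p_0b_0\geq4$. Thus \eqref{eq:agmon} applies to $\cH_0$ for all $|k|\geq2$, and to $\cA_0$ for $|k|\geq3$.

This proves (a) for sources whose limit at $-\infty$ vanishes. A general source is asymptotic to $v^lq(\theta)$, with $l\in\{0,1\}$. The limit $2\de_y^2+\frac12\de_\theta^2-4$ of $\cH_0$ acts on $v^l\e^{ik\theta}$ as multiplication by $2l^2-4-k^2/2$, which is at most $-k^2/2$. We solve for this term explicitly and cut the solution off at $\xi\approx1$. The error is a source of the type already treated.

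It remains to prove the weighted estimate in (b) for $|k|=2$. On $\{\xi\geq1\}$ it follows from the unweighted one. On $\{\xi<1\}$ we write the Green's function as
\begin{align*}
\tfrac14\e^{-2|\ell-\ell'|}=\tfrac14\e^{2(\ell-\ell')}-\tfrac12\mathbf 1_{\ell'<\ell}\sinh2(\ell-\ell').
\end{align*}
The first term produces a multiple of $r^2=v(\mathrm{const}+O(v))$. The second is bounded on $r^{5/2}L^2({\rm d}\ell)$ by Young's inequality, and gains two derivatives.

For the last statement, write
\begin{align}\label{eq:comm}
\Gamma^\alpha(\cA\varphi)-\cA_0\Gamma^\alpha\varphi=\sum_{\alpha'\leq\alpha}\binom\alpha{\alpha'}\cA^{(\alpha')}\Gamma^{\alpha-\alpha'}\varphi ,
\end{align}
where $\cA^{(0)}=\cA-\cA_0$, and for $\alpha'\neq0$ the operator $\cA^{(\alpha')}$ has coefficients $\Gamma^{\alpha'}p^{\pm1}$. All these coefficients vanish at $-\infty$. The sum of their norms with the weights $\sw_{\alpha'}(\rho)$ is $O(\lambda+\eps)$, with a constant independent of $\lambda$. The same is true for $b$. So the commutators are absorbed.
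\end{proof}

\subsection{The Rayleigh equation}
The next lemma is a limiting absorption principle, proved by compactness as in \cite{WZZ,IJlin}. The comparison with the explicit solution for $k=1$ is taken from \cite{BCV}. For $z\notin\RR$ let $\Pi_z=\chi v/(v-z)$.

\begin{lemma}\label{lem:LAP}
The operator $\Pi_z:H^1\to H^{-1}$ is bounded uniformly in $z\notin\RR$. For $a\in\{0,3/4\}$ and $\varphi\in v^aH^1$,
\begin{align*}
\norm{v^{-a}\varphi}_{H^1}\lesssim\norm{v^{-a}(\cA_0-b_0\Pi_z)\varphi}_{H^{-1}},\qquad\text{uniformly in }z\notin\RR .
\end{align*}
\end{lemma}
\begin{proof}
We work on one mode $k$. For $y<0$,
\begin{align*}
\frac v{v-z}=\frac v{v+|z|}+\de_y\Lambda_z,\qquad \Lambda_z=\log\frac{v-z}{v+|z|}.
\end{align*}
The function $\Lambda_z$ depends only on $y-\log|z|$ and $\arg z$, and is uniformly bounded in $L^2+L^\infty$. An integration by parts shows that $\Pi_z:H^1\to H^{-1}$ has norm $O(|k|^{-1/2})$. By \eqref{eq:agmon}, the operator $\cA_0-b_0v/(v+|z|)$ is uniformly invertible in the weighted spaces. This proves the lemma for large $|k|$.

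Fix $k$, and suppose that the estimate fails along $z_n$ and normalized $\varphi_n$. The remaining term $b_0\de_y\Lambda_{z_n}$ is uniformly small outside a large window around $y=\log|z_n|$. In particular $z_n$ is bounded. If $z_n\to0$, we translate $y$ by $\log|z_n|$ and renormalize. Along a subsequence, $b_0\de_y\Lambda_{z_n}$ then converges in norm to a compact operator. So $\varphi_n$ has a nonzero weak limit $\varphi$, which solves
\begin{align}\label{eq:ray}
-\de_\ell^2\varphi+k^2\varphi+\frac{r^2\beta}{w-z\mp i0}\varphi=0 .
\end{align}
Here either $w=w_0$ and $z\neq0$, or $w=r^2$, $\beta=8$ and $|z|=1$. In both cases $\de_\ell^2w+2\de_\ell w=r^2\beta$. The weighted bound excludes the growing solutions at both ends, so $\varphi$ decays exponentially in $\ell$.

Multiply \eqref{eq:ray} by $\bar\varphi$ and integrate. If $z\notin\RR$, the imaginary part shows that $\beta\varphi=0$, and so $\varphi=0$. If $z<0$, the potential is nonnegative and $\varphi=0$. If $w=w_0$ and $z\geq w_0(R_0)$, then $\varphi=0$ by \ref{V3}. In the remaining case $z=w(r_z)$ with $\beta(r_z)>0$, and the imaginary part gives $\varphi(r_z)=0$. For $r>r_z$ the potential is nonnegative, so $\varphi=0$ there. For $r<r_z$ the positive function $h=r(z-w)$ solves \eqref{eq:ray} with $k=1$. Therefore
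\begin{align*}
\int_{r<r_z}h^2|\de_\ell(\varphi/h)|^2+(k^2-1)|\varphi|^2\dd\ell=0 .
\end{align*}
Thus $\varphi=0$ in every case, which is a contradiction.
\end{proof}

\subsection{Boundedness of the linearized flow}
The linearization of \eqref{eq:F} is $\de_tF+\de_\theta L_0F=0$, where $L_0=v-vb_0\cA_0^{-1}$. Let $\cX$ be the space of $F$ supported in $\{y\leq0\}$ such that $\norm{v^{-2}F}_*<\infty$ and $(v^{-2}F)^\flat$ is a combination of $\e^{\pm2i\theta}$.

\begin{lemma}\label{lem:group}
The norm $\norm F_\cX=\sup_{t\geq0}\norm{v^{-2}\e^{-t\de_\theta L_0}F}_*$ is equivalent to $\norm{v^{-2}F}_*$ on $\cX$.
\end{lemma}
\begin{proof}
We first bound the flow on $\cX_0=v^{5/4}L^2(y<0)$, by Kato's smoothing argument \cite{Ka}. Fix a mode $k$. We have $\sup_y|h|^2\lesssim|k|^{-1}\norm h_{H^1}^2$. By Plancherel's theorem in the variable $kv$,
\begin{align}\label{eq:kato}
\Big\|v^{1/2}\int\e^{ikvt}h(t,y)\dd t\Big\|_{L^2(y<0)}\lesssim|k|^{-1}\norm h_{L^2_tH^1}.
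\end{align}
By duality, $\norm{v^{-3/4}\e^{-ikvt}F(0)}_{L^2_tH^{-1}}\lesssim|k|^{-1}\norm{F(0)}_{\cX_0}$.

On this mode $L_0-v$ is compact. By Lemma \ref{lem:LAP} the spectrum of $L_0$ is real, so the solution $F(t)$ grows subexponentially. Let $\varphi=\cA_0^{-1}F$. For $\kappa>0$, the Fourier transform in time of $\mathbf 1_{t>0}\e^{-\kappa t}\varphi$ solves a Rayleigh equation, whose right side is the transform of $\mathbf 1_{t>0}\e^{-\kappa t-ikvt}F(0)$. Lemma \ref{lem:LAP}, Plancherel's theorem and the limit $\kappa\to0$ give
\begin{align*}
\norm{v^{-3/4}\varphi}_{L^2_tH^1}\lesssim|k|^{-1}\norm{F(0)}_{\cX_0}.
\end{align*}
Duhamel's formula for $\de_tF+ikvF=ikvb_0\varphi$ and \eqref{eq:kato} now yield $\norm{F(t)}_{\cX_0}\lesssim\norm{F(0)}_{\cX_0}$, uniformly in $k$.

It suffices to show that $L_0$, which commutes with the flow, is an isomorphism from $\cX_0$ onto $\cX$. This is a version of the depletion trick of \cite{BCV}. Boundedness follows from Lemma \ref{lem:ell}(b) with $T=1$, and injectivity from $L_0\cA_0=v\cH_0$. Given $F\in\cX$, let $\varphi=\cH_0^{-1}(F/v)\in vH^2_*$. Then $(\varphi/v)^\flat$ is a combination of $\e^{\pm2i\theta}$, and
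\begin{align}\label{eq:harmonic}
\big(2\de_y^2+\tfrac12\de_\theta^2\big)(\e^y\e^{\pm2i\theta})=0 .
\end{align}
Hence $\cA_0\varphi=F/v+b_0\varphi$ belongs to $\cX_0$, and $L_0\cA_0\varphi=F$.
\end{proof}

We will compare \eqref{eq:F} with the linearized flow. Since $\Gamma$ commutes with $t\de_t$, and with $tv$ on the support of $F$ and $b$,
\begin{align}
\de_t\Gamma^\alpha F+\de_\theta L_0\Gamma^\alpha F&=v\de_\theta e_\alpha+t^{-1}\Gamma^\alpha(t\cN),\label{eq:Falpha}\\
e_\alpha&=\big(\Gamma^\alpha(b\phi)-b_0\Gamma^\alpha\phi\big)-b_0\cA_0^{-1}\big(\Gamma^\alpha(\cA\phi)-\cA_0\Gamma^\alpha\phi\big).\label{eq:ealpha}
\end{align}

\section{Inviscid damping and vorticity depletion}\label{sec:decay}

\subsection{Structure of the nonlinearity}
We have $vg=(1+\de_y)(pU_1)+p^{-1}\de_\theta U_2$ and $\de_\theta U_1=(1+\de_y)U_2$ for $y\leq0$. These identities give
\begin{align*}
U_1vg=\nabla^{\leq1}(cUU),\qquad U_2vg=\de_y^{\leq1}(cU_1U_2)+\de_\theta(cUU),\qquad \nu vg=\de_y^{\leq1}(c\nu U_1)-p\,\de_y\nu\,U_1+\de_\theta(c\nu U_2).
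\end{align*}
Recall that $A=-\nu-U_2/j$. The second formula in \eqref{eq:N} therefore takes the two forms
\begin{align}\label{eq:structure}
\cN/v=\big(\de_y^{\leq1}(cAvg)+\de_\theta\nabla^{\leq1}(X_2)\big)_{\neq}=\big(\de_y^{\leq2}(X_1)+\de_\theta\nabla^{\leq1}(X_2)\big)_{\neq}.
\end{align}
Here $X_1$ stands for terms $cU_1U_2$, $cU_1\nu$ and $cU_1\de_y\nu$, and $X_2$ stands for terms $cUU$ and $cU\nu$. We include the cutoff $\chi$ in $c$. Each term $X_1$ contains a factor that decays like the radial velocity.

\subsection{Proof of Proposition \ref{prop:decay}}
We claim that for $\lambda_*\leq\rho<\rho+\varkappa\leq\rho_+$,
\begin{align}\label{eq:twobounds}
\cD(\rho)\lesssim\varkappa^{-C}T^C\eps,\qquad \cD(\rho)\lesssim\varkappa^{-C}\big(\eps+T^{-1/6}\cD(\rho+\varkappa)\big).
\end{align}
If $\varkappa\gtrsim T^{-4\eta}$ and $\eta$ is small, then $\varkappa^{-C}T^{-1/6}\lesssim T^{-1/12}$. We divide $[\rho,\rho_+]$ into a fixed large number of equal parts, use the first bound on the last part and the second bound on all the others, and obtain the proposition.

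In the proof of \eqref{eq:twobounds} all norms are Gevrey norms. The radius decreases from $\rho+\varkappa$ to $\rho$ in finitely many equal steps, so each $\Gamma$ costs $\varkappa^{-\sigma}$. Products are estimated by \eqref{eq:tame}, and low factors are bounded using $\cD(\lambda_*)\leq1$. We write $\cD=\eps+\cD(\rho+\varkappa)$, and we let $\cE$ denote the right side of the second bound in \eqref{eq:twobounds}. The exponent $C$ in $\cE$ may increase from line to line. By \eqref{eq:coef} and $v=\xi/T$,
\begin{align}\label{eq:ABE}
|A|_{\gamma-1}+|B|_0+|E|_0+[U]_\gamma\lesssim T^{-1-\gamma}\varkappa^{-C}\cD ,
\end{align}
and as low factors these quantities are $O(T^{-1-\gamma})$. Equation \eqref{eq:g} can be written as
\begin{align}\label{eq:Yg}
Yg=-Sg+t\big(b\,\de_\theta\Phi+(2+\de_y)(pj\nu)+Eg-AYg-B\de_\theta g\big).
\end{align}

\paragraph{Step 1: the crude bound.}
By \eqref{eq:boot} and Lemma \ref{lem:ell}(b) with $T=1$, we have $\norm\Phi_{H^2_*}+\norm\mu_{H^1_*}\lesssim\eps$. By \eqref{eq:sob}, all the terms of $\cD(\rho)$ that involve $\Phi$ or $\mu$ are then $O(\varkappa^{-C}T^C\eps)$, and so are $A$, $B$ and $E$. In \eqref{eq:Yg}, the part of $tAYg$ in which $A$ is low is absorbed, since $|tA|_0\lesssim T^{-\gamma}$. We obtain a bound on $\norm{Yg}_\gamma$, then on $|g|_\gamma$ by \eqref{eq:sob}, and then on $|Yg|_\gamma$ by \eqref{eq:Yg} again. This proves the first bound in \eqref{eq:twobounds}.

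\paragraph{Step 2: the mean flow.}
On $\{\xi<1\}$ we use the first formula for $\cR$ in \eqref{eq:mu}. On $\{\xi\geq1\}$ we use the second, together with $v^{-1}=T/\xi$ and $\de_y\avg{h_1h_2}=\avg{h_2Yh_1+h_1Yh_2}$. In both regions we get $\norm\cR_{2\gamma-2}\lesssim\varkappa^{-C}T^{-1-2\gamma}\cD$. By \eqref{eq:mutilde} and \eqref{eq:coef},
\begin{align}\label{eq:meanest}
\norm{t\cR}_{-1}+\norm{t\de_t\tilde\mu}_{-1}\lesssim\varkappa^{-C}T^{-1/2}\cD .
\end{align}
Since $t\de_t$ commutes with $\Gamma$, we may integrate in time from \ref{H2}. Using also $Y\mu=\de_y\mu=t\de_t\mu-S\mu$ and \eqref{eq:sob}, we find
\begin{align*}
[\mu]_{-1}+\norm{\avg g}_{-1}\lesssim T^{-1/3}\cE .
\end{align*}

\paragraph{Step 3: depletion.}
By the first formula in \eqref{eq:N}, \eqref{eq:ABE} and \eqref{eq:scale},
\begin{align}\label{eq:Nest}
\norm{t\cN/v^2}_*\lesssim T^\gamma\norm{t\cN/v^2}_\gamma\lesssim\varkappa^{-C}T^{-\gamma}\cD\lesssim\cE .
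\end{align}
As $t\de_t=S+\de_y$, equation \eqref{eq:F} reads
\begin{align}\label{eq:Hphi}
\cH(t\de_\theta\phi)=v^{-1}\big(t\cN-(S+\de_y)F\big).
\end{align}
Lemma \ref{lem:ell}(a) at the scale $1$ gives $\norm\Phi_{H^1_*}\lesssim T^{-1}\cE$. Since $\Phi^\flat$ is a combination of $\e^{\pm2i\theta}$, it follows from \eqref{eq:harmonic} that $\norm{v^{-1-\gamma}F}_{H^{-1}}\lesssim T^{-1}\cE$. On the other hand, $F-v^2g_{\neq}^\flat$ has size $\eps$ in $v^{2+\gamma}L^2(y<0)$ by \eqref{eq:boot}. We test each $\Gamma^\alpha F$ against $\e^{\pm2i\theta}$ times a bump function supported where $\xi\approx1$. This gives $T^{-2}\norm{g^\flat_{\neq}}_{L^2_\theta}\lesssim T^{-2-\gamma}\cE$. By \eqref{eq:scale} and Step 2,
\begin{align*}
\norm g_\gamma\lesssim T^{-\gamma}\cE .
\end{align*}
We now apply Lemma \ref{lem:ell}(a) to \eqref{eq:Hphi} at the scale $T$, and then use \eqref{eq:Yg} and \eqref{eq:sob}. The result is
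\begin{align}\label{eq:first}
\norm\Phi_{H^1_\gamma}+\norm U_\gamma\lesssim T^{-1-\gamma}\cE,\qquad [g]_\gamma\lesssim T^{-\gamma}\cE .
\end{align}

\paragraph{Step 4: the radial velocity and the derivative $Y\Phi$.}
Let $\Psi=t\de_\theta\phi+v^{-1}t\de_t\phi=v^{-1}(Y\phi+S\phi)$. When we apply $\cH$, the terms $v^{-1}t\de_tF$ cancel by \eqref{eq:Hphi}. The commutator $[\cA,v^{-1}]$ has order one, so
\begin{align*}
\cH\Psi=t\cN/v+\nabla^{\leq2}(c\Phi)+\nabla^{\leq1}(cS\Phi).
\end{align*}
By Lemma \ref{lem:ell}(a), for $i\in\{0,1\}$ and $a\in\{\gamma-1,\gamma\}$,
\begin{align}\label{eq:Psi}
\norm{Y\Phi}_{H^i_a}\lesssim\varkappa^{-C}\norm\Phi_{H^i_a}+T\norm{\cN/v}_{H^{i-2}_a}.
\end{align}
We use this three times. The high factors are always quantities that have already been estimated. We also use the identity
\begin{align}\label{eq:dtheta}
\de_\theta=(1+tv)^{-1}(Y+\de_\theta-\de_y).
\end{align}

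First take $(i,a)=(0,\gamma)$. By \eqref{eq:prod}, \eqref{eq:scale} and \eqref{eq:first}, we have $T\norm{X_1}_\gamma+T\norm{X_2}_\gamma\lesssim T^{-1-\gamma}\cE$. So \eqref{eq:structure} and \eqref{eq:Psi} give $\norm{Y\Phi}_\gamma\lesssim T^{-1-\gamma}\cE$, and \eqref{eq:dtheta} gives
\begin{align*}
\norm\Phi_{\gamma-1}+\norm A_{\gamma-1}\lesssim T^{-1-\gamma}\cE .
\end{align*}

Next take $(i,a)=(1,\gamma)$ and the first form in \eqref{eq:structure}, treating $\de_\theta$ as one of the $\Gamma$. We have
\begin{align*}
T\norm{Avg}_\gamma\lesssim T^\gamma\norm{A\xi g}_{2\gamma}\lesssim T^{-1}\norm g_\gamma+\norm A_{\gamma-1}\lesssim T^{-1-\gamma}\cE .
\end{align*}
Thus $\norm{Y\Phi}_{H^1_\gamma}\lesssim T^{-1-\gamma}\cE$. Since $[\de_y,Y]=tv'\de_\theta$, it follows with \eqref{eq:sob} that $[\nabla\Phi]_\gamma+[U]_\gamma\lesssim T^{-1-\gamma}\cE$.

Finally take $(i,a)=(0,\gamma-1)$ and the second form in \eqref{eq:structure}. Each $X_1$ contains one of the factors $U_2$, $\nu$, $\de_y\nu$, so $T\norm{X_1}_{\gamma-1}\lesssim T^{-1-\gamma}\cE$. By \eqref{eq:dtheta},
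\begin{align*}
T\norm{\de_\theta X_2}_{H^{-1}_{\gamma-1}}\lesssim T\big(\norm{X_2}_\gamma+\norm{YX_2}_\gamma+\norm{\de_\theta X_2}_\gamma\big)\lesssim T^{-1-\gamma}\cE .
\end{align*}
Hence $\norm{Y\Phi}_{\gamma-1}\lesssim T^{-1-\gamma}\cE$. The two inequalities in \eqref{eq:sob} now bound $|\Phi|_{\gamma-1}$ and $|Y\Phi|_0$, and \eqref{eq:Yg} bounds $|Yg|_\gamma$. We have estimated every term of $\cD(\rho)$ by $\cE$, which proves \eqref{eq:twobounds}.\qed

\section{Propagation of high derivatives}\label{sec:high}

\subsection{Time-weighted norms}
Let $N=T^\eta$. To each multi-index $\alpha$ we attach
\begin{align*}
n=|\alpha|+N,\qquad \kappa=nT^{-1-\delta},\qquad \tau=n^{1/12},\qquad h^\alpha=\sw_\alpha(\rho_1)\e^{-\kappa(t-T)}\Gamma^\alpha h .
\end{align*}
Note that $T^\delta\leq n^{1/60}$. For $|d|\leq3$ define
\begin{align*}
\tn h_{X,d}=\sum_\alpha n^d\norm{h^\alpha}_{L^2(T,t_*;X)} .
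\end{align*}
We write $Q_1\preceq Q_2$ if $Q_1\lesssim Q_2+\eps T^C$. We use the following rules.
\begin{enumerate}[label=(\roman*)]
\item $\tn{\Gamma h}_{X,d}\lesssim\tn h_{X,d+\sigma}$, and $\tn h_{X,d-d'}\leq N^{-d'}\tn h_{X,d}$ for $d'>0$.
\item The tame estimate \eqref{eq:tame} holds with the high factor in $\tn\cdot$ and the low factor in $L^\infty_t$. Indeed, the value of $n$ for the high factor is comparable to that for the product, and $\kappa$ increases with $|\alpha|$. In a commutator $[\Gamma^\alpha,h_1]h_2$, by \eqref{eq:leibniz}, the part in which $h_1$ is low gains a factor $(1+|\alpha|)^{1-\sigma}\lesssim N^{\sigma-1}n^{1-\sigma}$.
\item The data at $t=T$, the coefficients and $\nu$ are controlled at the radius $\rho_0$, and $n^3\sw_\alpha(\rho_1)\lesssim T^C\sw_\alpha(\rho_0)$. Also $\cD(\lambda_*)\lesssim\eps$ by Proposition \ref{prop:decay}. So the data contribute $O(\eps T^C)$, and so does every term whose high factor is a coefficient or $\nu$. In particular Lemma \ref{lem:ell} holds for $\cH$ and $\cA$ in the norms $\tn\cdot$, with $\preceq$ in place of $\lesssim$.
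\end{enumerate}
Rule (iii) is the purpose of the delay in \eqref{eq:coord}. As low factors, we have the pointwise bounds
\begin{align}\label{eq:lowfactors}
|U|+|\nu|+|\de_y\nu|\lesssim T^{-1},\qquad |v\Phi|+|v\nu|\lesssim T^{-2},\qquad |g|_0+|Yg|_0\lesssim1 .
\end{align}

We also need the sum spaces $H^+_\tau$ and $H^-_\tau$, with norms
\begin{align*}
\norm h_{H^\pm_\tau}=\inf_{h=h_1+h_2}\big(\norm{h_1}_{H^{\pm1}}+\tau\norm{h_2}_{H^{\pm1-1}}\big).
\end{align*}
These are equivalent to Hilbert norms given by Fourier multipliers. The operator $\cA_0$ is an isomorphism from $H^+_\tau$ to $H^-_\tau$, uniformly in $\tau$, and $\norm h_{H^{-2}}\leq\norm h_{H^-_\tau}\leq\tau\norm h_{H^{-2}}$. Set
\begin{align*}
\cG_d=T^{-1}\tn g_{-1,d},\qquad D_d=\tn{vU}_{L^2,d},\qquad P_d=T\tn{v\de_\theta\phi}_{L^2,d},\qquad \cK_d=\tn F_{H^-_\tau,d}.
\end{align*}
Here $\cG_d$ is built on the norm $\norm\cdot_{-1}$, so it controls $\tn{vg}_{L^2,d}$. The quantity $D_d$ controls $\nabla\phi$ and $M$ in $L^2$, and $F$ in $H^{-1}$. By \eqref{eq:structure} and \eqref{eq:lowfactors},
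\begin{align}\label{eq:Nneg}
\tn\cN_{H^{-2},d}\preceq T^{-1}D_d .
\end{align}

\subsection{Damping of the velocity}
\begin{lemma}\label{lem:K}
For $|d|\leq2$ we have $\cK_d\preceq D_{d-1+4/15}$.
\end{lemma}
\begin{proof}
Fix $\alpha$ and let $\Lambda=\tau\kappa$. We split $F^\alpha$ into the time frequencies below and above $\Lambda$. By \eqref{eq:Falpha},
\begin{align*}
(\de_t+\kappa+\de_\theta L_0)F^\alpha=v\de_\theta\tilde e+\tilde\cN\qquad\text{on }[T,t_*],
\end{align*}
where $\tilde e$ and $\tilde\cN$ are $e_\alpha$ and $t^{-1}\Gamma^\alpha(t\cN)$ multiplied by $\sw_\alpha(\rho_1)\e^{-\kappa(t-T)}$. Extend $F^\alpha$ by zero for $t<T$, and by solving the equation with zero right side for $t>t_*$. It decays exponentially, by Lemma \ref{lem:group}. Let $\cP=(1+\Lambda^{-1}\de_t)^{-4}$. This is a causal convolution in time.

\emph{Low frequencies.} Take the Fourier transform in $t$, with dual variable $\varsigma$, on the mode $k$. With $z=(i\kappa-\varsigma)/k$, the function $\hat\varphi=\cA_0^{-1}\widehat{F^\alpha}$ solves
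\begin{align*}
(\cA_0-b_0\Pi_z)\hat\varphi=\Pi_z\hat e+\frac{\hat Q}{\kappa+i\varsigma+ikv}.
\end{align*}
Here $\hat e$ is the transform of $\tilde e$, and $\hat Q$ is that of $\tilde\cN$ plus $F^\alpha(T)$ times a Dirac mass at $T$. Let $\tau'=\tau(1+|\varsigma|/\Lambda)$. Then $|v/(v-z)|\leq1+|\varsigma|/\kappa\leq\tau'$. This has two consequences. By Lemma \ref{lem:LAP}, $\Pi_z$ maps $H^+_\tau$ to $H^{-1}$ with norm $O(\tau'/\tau)$. Also, multiplication by $(\kappa+i\varsigma+ikv)^{-1}$ has norm $O(\kappa^{-1}\tau'^2)$ on $H^{-2}$.

Let $\varphi_2=\cA_0^{-1}\big((\kappa+i\varsigma+ikv)^{-1}\hat Q\big)$, so that $\norm{\varphi_2}_{L^2}\lesssim\kappa^{-1}\tau'^2\norm{\hat Q}_{H^{-2}}$. The difference $\hat\varphi-\varphi_2$ solves the Rayleigh equation with right side $\Pi_z(\hat e+b_0\varphi_2)$. Lemma \ref{lem:LAP} gives
\begin{align*}
\norm{\hat\varphi}_{H^+_\tau}\lesssim(\tau'/\tau)\norm{\hat e}_{H^+_\tau}+\kappa^{-1}\tau'^3\norm{\hat Q}_{H^{-2}} .
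\end{align*}
The symbol of $\cP$ is $O((\tau/\tau')^4)$. By Plancherel's theorem,
\begin{align}\label{eq:lowfreq}
\norm{\cP F^\alpha}_{L^2_tH^-_\tau}\lesssim\norm{\tilde e}_{L^2_tH^+_\tau}+\kappa^{-1}\tau^3\big(\norm{\tilde\cN}_{L^2_tH^{-2}}+\Lambda^{1/2}\norm{F^\alpha(T)}_{H^{-2}}\big).
\end{align}
The constant here does not depend on $\lambda$. By \eqref{eq:ealpha}, \eqref{eq:comm} and rule (iii), the terms $\tilde e$ contribute $O(\lambda+\eps)\cK_d+O(\eps T^C)$ after summation, with the first constant independent of $\lambda$. We absorb them by taking $\lambda$ and $\eps$ small. By \eqref{eq:Nneg}, the terms $\tilde\cN$ contribute $D_{d-1+1/4+1/60}$.

\emph{High frequencies.} Here we do not use the equation. The operator $1-\cP$ is $\Lambda^{-1}\de_t$ composed with a bounded causal convolution, and
\begin{align*}
\de_tF^\alpha=-\kappa F^\alpha+t^{-1}\big((S+\de_y)F\big)^\alpha .
\end{align*}
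Therefore, up to a term involving $F^\alpha(T)$, the norm of $(1-\cP)F^\alpha$ in $L^2(T,t_*;H^-_\tau)$ is at most a constant times
\begin{align*}
\tau^{-1}\norm{F^\alpha}_{L^2_tH^-_\tau}+(\Lambda T)^{-1}\big(\norm{(SF)^\alpha}_{L^2_tH^-_\tau}+\tau\norm{F^\alpha}_{L^2_tH^{-1}}\big),
\end{align*}
with all norms taken on $[T,t_*]$. Now $(\Lambda T)^{-1}\leq n^{-1-1/12+1/60}$ and $\sigma-1-\frac1{12}+\frac1{60}=-\frac1{60}$. So these terms contribute $\cK_{d-1/60}+D_{d-1+1/60}$. The first is absorbed, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:orr}
We have $D_0+P_0\preceq T^{-1}\cG_{3/4}$.
\end{lemma}
\begin{proof}
Apply the last estimate of Lemma \ref{lem:ell}(a), with $i=0$, to \eqref{eq:Hphi}. By \eqref{eq:Nneg} and Lemma \ref{lem:K},
\begin{align}\label{eq:P}
P_d\preceq\cK_{d+\sigma}+D_d\preceq D_{d+1/3}\qquad(|d|\leq1/2),
\end{align}
since $\frac1{20}+\frac4{15}<\frac13$. Next we pair $\cA_0\phi^\alpha$ with $\phi^\alpha$, absorb the commutator \eqref{eq:comm}, and use
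\begin{align*}
|(F^\alpha,\phi^\alpha)_{L^2}|^{1/2}\leq Tn^{-5/12}\norm{v\phi^\alpha}_{L^2}+T^{-1}n^{5/12}\norm{v^{-1}F^\alpha}_{L^2}.
\end{align*}
This gives
\begin{align*}
\tn{\nabla\phi}_{L^2,1/3}\preceq P_{-1/12}+T^{-1}\cG_{3/4}\preceq D_{1/4}+T^{-1}\cG_{3/4}.
\end{align*}
For the mean flow, \eqref{eq:mu} reads $\de_tM=v\nu\avg{vg}+pjv^2\nu+\avg{vg\,\de_\theta\phi}/j$. Solving $(\de_t+\kappa)M^\alpha=\cdots$ gains a factor $\kappa^{-1}$ in $L^2_t$. So by \eqref{eq:lowfactors},
\begin{align*}
\tn M_{L^2,1/3}\preceq T^{1+\delta}\big(T^{-2}\cG_{-2/3}+T^{-1}P_{-2/3}\big)\preceq T^{-1}\cG_0+P_{-1/2}\preceq T^{-1}\cG_0+D_0 .
\end{align*}
Adding the last two estimates gives $D_{1/3}\preceq D_{1/4}+T^{-1}\cG_{3/4}$. We absorb $D_{1/4}$ and conclude by \eqref{eq:P}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:high}}
We first claim that
\begin{align}\label{eq:cU}
\cU:=T^{-1}\big(\tn U_{-1,0}+\tn{\xi\de_\theta\Phi}_{-1,0}\big)\preceq D_0+P_0+T^{-1}\cG_0\preceq T^{-1}\cG_{3/4}.
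\end{align}
On $\{\xi\geq1\}$ the first inequality is the definition of $D_0$ and $P_0$. On $\{\xi<1\}$, let $\chi_1(\xi)$ be a Gevrey cutoff equal to $1$ for $\xi\leq1$ and to $0$ for $\xi\geq2$. Apply Lemma \ref{lem:ell}(b) to $\cA(\chi_1\phi)=\chi_1F+[\cA,\chi_1]\phi$, using
\begin{align*}
\norm{v^{-1}\chi_1F}_{-1}+\norm{v^{-1}\chi_1M}_{-1}\lesssim T^{-1}\norm g_{-1},\qquad \norm{v^{-1}[\cA,\chi_1]\phi}_{-1}\lesssim T\norm{\nabla\phi}_{L^2}.
\end{align*}
The second inequality in \eqref{eq:cU} is Lemma \ref{lem:orr}. Since $B=U_1/j-tvA$, it follows that the high factors $A$, $B$, $E$ and $\de_\theta\Phi$ are all $\preceq\cU$ in the norm $T^{-1}\tn\cdot_{-1,0}$.

Let $\cY=T^{-1}\tn{Yg}_{-1,1-\sigma}$. By \eqref{eq:Yg}, \eqref{eq:ABE} and \eqref{eq:lowfactors},
\begin{align*}
\cY\preceq\cG_1+T\cU+T^{-\gamma}\cY,\qquad\text{and so}\qquad\cY\preceq\cG_1 .
\end{align*}
Applying $\Gamma^\alpha$ to $t$ times \eqref{eq:g}, we get
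\begin{align*}
t\cV\Gamma^\alpha g=\Gamma^\alpha\Big(t\big(Eg+b\,\de_\theta\Phi+(2+\de_y)(pj\nu)\big)\Big)-[\Gamma^\alpha,tA]Yg-[\Gamma^\alpha,tB]\de_\theta g .
\end{align*}
Write this as $(\cV+\kappa)g^\alpha=H_\alpha$. By rules (i)--(iii),
\begin{align*}
T^{-1}\sum_\alpha\norm{H_\alpha}_{L^2_tH^0_{-1}}\preceq\cU+T^{-1-\gamma}N^{\sigma-1}(\cY+\cG_1)\preceq\big(T^{-1}N^{-1/4}+T^{-1-\gamma}N^{\sigma-1}\big)\cG_1 .
\end{align*}
Since $\kappa\gg T^{-1}$, Lemma \ref{lem:transport} gives
\begin{align*}
\kappa\norm{g^\alpha}_{L^2_tH^0_{-1}}+\kappa^{1/2}\norm{g^\alpha}_{L^\infty_tH^0_{-1}}\lesssim\norm{H_\alpha}_{L^2_tH^0_{-1}}+\kappa^{1/2}\norm{g^\alpha(T)}_{-1}.
\end{align*}
Summing in $\alpha$, we find
\begin{align*}
\cG_1\preceq\big(T^\delta N^{-1/4}+T^{\delta-\gamma}N^{\sigma-1}\big)\cG_1 .
\end{align*}
The factor in parentheses tends to zero as $T\to\infty$, so $\cG_1\lesssim\eps T^C$. Consequently $\sum_\alpha\norm{g^\alpha}_{L^\infty_tH^0_{-1}}\lesssim\eps T^C$. Finally, $\sw_\alpha(\rho_1)\e^{-\kappa(t-T)}\geq\e^{-N}\sw_\alpha(\rho_2)$ on $[T,2T]$, and $\norm\cdot_*\lesssim T^\gamma\norm\cdot_{-1}$.\qed

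\section{Propagation of low derivatives}\label{sec:low}
We prove Proposition \ref{prop:low}. By Proposition \ref{prop:decay}, $\cD(\rho)\lesssim\eps T^{C\eta}$ at the radius $\rho=(\rho_3+\rho_+)/2$. Passing from this radius to $\rho_3$, each $\Gamma$ costs $T^{C\eta}$.

\paragraph{The vorticity.}
Both differences in \eqref{eq:ealpha} are Leibniz sums of terms $\nabla^{\leq2}(c'\,\Gamma^{\alpha-\alpha'}\phi)$, with no derivative in the first one. Here $c'$ is $\Gamma^{\alpha'}$ of a coefficient, and it vanishes at $-\infty$. For such $c'$,
\begin{align*}
\norm{c'\Phi}_*\lesssim|c'|_*\norm\Phi_{L^\infty(y<0)}+\norm{c'}_{L^\infty}\norm\Phi_{L^2(y>0)} .
\end{align*}
Both norms of $\Phi$ on the right are $O(T^{-1-\gamma}\cD)$. By Lemma \ref{lem:ell}(b) with $T=1$ and $i=0$, and by \eqref{eq:Nest},
\begin{align*}
\sum_\alpha\sw_\alpha(\rho_3)\big\|v^{-2}\big(v\de_\theta e_\alpha+t^{-1}\Gamma^\alpha(t\cN)\big)\big\|_*\lesssim\eps T^{-1-\gamma+C\eta}.
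\end{align*}
The right side of \eqref{eq:Falpha} belongs to $\cX$, because the left side does. The linearized flow does not increase $\norm\cdot_\cX$. So Duhamel's formula and \ref{H1} give, for $\eta$ small and $T_0$ large,
\begin{align*}
\norm{F(t)}_{\cX;\rho_3}\leq(2-T^{-1/20})\eps+\eps T^{-1/8}\leq(2-(2T)^{-1/20})\eps .
\end{align*}
For the mean, $\norm{\avg g}_{*;\rho_3}\lesssim T^\gamma[\mu]_{-1;\rho_3}\lesssim\eps T^{-1/12+C\eta}$, which is at most $\eps$.

\paragraph{The coordinates.}
Let $t_*=2T$. For $3T/2\leq t\leq2T$ we have $\nu=0$, and so $\de_t\mu=\cR$. For $t$ near $2T$, changing variables in \eqref{eq:coord} gives
\begin{align*}
\mu(t)-\bar\mu_{2T}=\int\vartheta(at/T)\big(\mu(t)-\mu(at)\big)\frac{\dd a}a=\int\vartheta(at/T)\int_a^1(t\cR)(a't)\frac{\dd a'}{a'}\frac{\dd a}a .
\end{align*}
Dilations in time commute with $S$, and $\vartheta\in G^s$. Hence \eqref{eq:meanest} yields
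\begin{align*}
\norm{\mu(2T)-\bar\mu_{2T}}_{-1;\rho_3}\lesssim\eps T^{-1/2+C\eta}.
\end{align*}
Near $t=2T$ we have $\mu=\tilde\mu$. So \eqref{eq:meanest} and \ref{H2} also give $\norm{\mu(2T)}_{-1;\rho_3}\lesssim\eps T^{-2/5}$, and the same bound follows for $\bar\mu_{2T}$. On functions of $y$ alone, $S=-\de_y$. Lowering the radius to $\rho_4=\lambda_{2T}$ and using \eqref{eq:coef}, we obtain
\begin{align*}
\sum_{i\leq8}\norm{\de_y^i(\bar\mu_{2T}/p_{2T})}_{-1;\lambda_{2T}}\lesssim\eps T^{-2/5+C\delta}.
\end{align*}
The norms at the scales $T$ and $2T$ are equivalent. For $\eta$ small and $T_0$ large, these bounds give \ref{H2} at time $2T$.\qed

\appendix
\section{Preliminary technical lemmas}

\begin{lemma}[A priori regularity]\label{lem:apriori}
On bounded time intervals on which the coordinates are defined, the functions $g$, $\Phi$, $\mu$ and $I/v$ have the form $h^\flat(t,\theta)+v^{1/2}\tilde h$ for $y\leq0$, with $h^\flat$ and $\tilde h$ in $G^s$ as functions of $(t,y,\theta)$. The limit $g^\flat$ is a trigonometric polynomial of degree at most two, and $\Phi^\flat$ is a combination of $\e^{\pm2i\theta}$. All the Gevrey norms used above are finite for every radius and continuous in time. For fixed $T_0$, the norms of $\omega-\Omega$, $g$, $\Phi$, $\mu$ and $(I^{in}-I_0)/v$ on $[0,T_0]$ tend to zero with $\eps_0$.
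\end{lemma}
\begin{proof}
It is classical that a smooth solution of the Euler equations with $G^s$ vorticity remains in $G^s$ on bounded time intervals, with bounds that depend only on those of the data and on the interval \cite{LO,KV}. The energy estimate that proves this involves only $\omega$ and the gradient of the velocity, so it applies to compactly supported vorticity on $\RR^2$. Differentiating \eqref{eq:Euler} repeatedly in time gives $G^s$ bounds in $(t,x)$, by the Leibniz rule.

By symmetry, $\zeta$ and $\phi$ vanish to second order at the origin, and the quadratic part of $\phi$ has zero angular mean. Taylor's formula gives the stated form of $\zeta/r^2$ and $\phi/r^2$ in the variables $(t,\log r,\theta)$. This form is preserved by products, quotients, derivatives, the integrals defining $M$ and $\bar\mu_T$, and the change of variable from $\log r$ to $y$. For $y\geq y_*$ the function $\phi$ is harmonic and decays. Finiteness and continuity of the norms follow from $s<\sigma$.

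Finally, $\omega-\Omega\to0$ in $L^2$ as $\eps_0\to0$, uniformly on $[0,T_0+1]$, by the usual energy estimate for the difference of two solutions. Interpolation with the uniform $G^s$ bounds gives convergence in $G^{s'}$ for $s<s'<\sigma$. The operations above are continuous in this class.
\end{proof}

\begin{lemma}[Transport estimate]\label{lem:transport}
Suppose that $|A|_0+|B|_0+\norm{YA}_{L^\infty(y<0)}+\norm{\de_\theta B}_{L^\infty(y<0)}\lesssim T^{-1}$ on $[T,t_*]$, as is the case under \eqref{eq:boot}. Let $\cV h=H$, where $h$ is supported in $\{y\leq y_*\}$ and $h^\flat$ is a trigonometric polynomial of degree at most two. Then, in a norm that is uniformly equivalent to $\norm\cdot_{-1}$,
\begin{align*}
\frac{\rm d}{{\rm d}t}\norm h\lesssim T^{-1}\norm h+\norm H .
\end{align*}
\end{lemma}
\begin{proof}
Let $\tilde h=h-\chi_1(\xi)h^\flat$, and use the norm $\norm{h^\flat}_{L^2_\theta}+\norm{\xi^{-\gamma}(1+\xi)^{1+\gamma}\tilde h}_{L^2}$. We have $\de_th^\flat+B^\flat\de_\theta h^\flat=H^\flat$ and
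\begin{align*}
\cV\tilde h=H-\chi_1H^\flat-\chi_1(v+tvA+B-B^\flat)\de_\theta h^\flat-Ah^\flat\de_y\chi_1 .
\end{align*}
The last two terms have norm $O(T^{-1})\norm{h^\flat}_{L^2_\theta}$. The spatial part of $\cV$ has divergence $YA+\de_\theta B$, and $\cV$ applied to the logarithm of the weight is $O(|A|)$. The $L^2$ energy estimate gives the claim.
\end{proof}

\begin{lemma}[Truncated Gaussian vortices]\label{lem:example}
Let $\chi_2\in G^s$ be nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1/2]$, positive on $[0,1)$ and zero on $[1,\infty)$. For $R_0$ large, $\Omega=\e^{-r^2}\chi_2(r/R_0)$ satisfies \ref{V1}--\ref{V3} for all $m\geq2$.
\end{lemma}
\begin{proof}
Only \ref{V3} needs a proof. The positive function $ru(r)$ solves \eqref{eq:ray} with $k=1$ and $z=u(0)$. Hence $\int(|\varphi'|^2+r^{-2}|\varphi|^2-u^{-1}\beta|\varphi|^2)r\dd r\geq0$. It therefore suffices to show that
\begin{align*}
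\frac{r^2\beta\,u(R_0)}{u\,(u-u(R_0))}\leq2\qquad\text{on }(0,R_0).
\end{align*}
We have $u\approx(1+r)^{-2}$. For $r\leq R_0/2$ we have $u-u(R_0)\gtrsim u$, and the left side is $O(R_0^{-2})$. For $r\geq R_0/2$ we have $u-u(R_0)\gtrsim(R_0-r)R_0^{-3}$ and $\beta\lesssim(R_0-r)\e^{-R_0^2/4}$, so the left side is exponentially small.
\end{proof}

\end{document}
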